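\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[hmargin=2.8cm,vmargin=2cm]{geometry}
\usepackage{amssymb,mathtools,paralist}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Sset}{\mathbb{S}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Esing}{\mathcal{E}^{\mathrm{sg}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\defeq}{\coloneqq}
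\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\St}{St}

\title[Motion by curvature of networks of line defects]{Motion by curvature of networks of line defects for a general compact vacuum manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q56 (53E10, 58E20, 49Q20, 76A15)}
\keywords{Ginzburg--Landau heat flow, singular energy, non-abelian defects, curvature flow of networks}

\begin{document}

\begin{abstract}
We prove that line defects of the three-dimensional Ginzburg--Landau heat flow move by curvature for every compact vacuum manifold. For well-prepared initial data, the energy concentrates on a network of curves whose tensions are the singular energies of their charges and balance at triple junctions. This network follows the curvature flow as long as the latter is smooth. The fundamental group can be infinite or non-abelian. The junctions, if there are any, are required to minimise the mass at the initial time, and we show that all junctions of three systolic charges do so. The result applies to disclination lines in the Landau--de Gennes model and to non-abelian networks in biaxial nematics.
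\end{abstract}

\maketitle

\section{Introduction}

In this paper, \(\Omega\) stands for the space \(\Rset^3\) or the torus \(\Rset^3/\Zset^3\), and \(\N\subset\Rset^\nu\) is a smooth compact connected manifold which is not simply connected. We assume that \(\N\) is the zero set of a potential \(F\in\mathcal C^\infty(\Rset^\nu,[0,+\infty))\) and that, for some \(c,R>0\), one has \(\N\subset B_R\) and
\begin{equation}\label{eq_F}
F(z)\ge c\dist(z,\N)^2\quad\text{if }\abs z\le R,\qquad z\cdot\nabla F(z)\ge0\quad\text{if }\abs z\ge R.
\end{equation}
The \emph{Ginzburg--Landau energy} of a map \(u:\Omega\to\Rset^\nu\) on a set \(A\) is
\[
E_\eps(u;A)\defeq\int_A e_\eps(u),\qquad e_\eps(u)\defeq\frac{\abs{Du}^2}{2}+\frac{F(u)}{\eps^2},
\]
and its gradient flow is
\begin{equation}\label{eq_flow}
\partial_t u=\Delta u-\frac{\nabla F(u)}{\eps^2}.
\end{equation}
Initial data will be smooth, with values in \(\bar B_R\); when \(\Omega=\Rset^3\), each of them is equal to a point of \(\N\) outside a compact set. The solution is then global and smooth, it stays in \(\bar B_R\), and its energy is nonincreasing.

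The nontrivial loops of \(\N\) give rise to \emph{line defects}, whose energy per unit length is of the order of \(\abs{\log\eps}\). They are the vortex filaments of superfluids when \(\N=\Sset^1\), and the disclination lines of nematic liquid crystals when \(\N=\Rset P^2\). For richer fundamental groups, the lines can meet and form \emph{networks}. The standard example is that of biaxial nematics, where \(\pi_1(\N)\) is the quaternion group \cite{Mermin,PT}; trivalent networks governed by this group have been produced in the laboratory \cite{WVBS}.

The static theory goes back to Bethuel, Brezis and H\'elein \cite{BBH} for the circle. Monteil, Rodiac and Van Schaftingen \cite{MRV,MRV2} have extended it to any compact manifold on planar domains, where a defect with charge \(\gamma:\Sset^1\to\N\) costs \(\Esing(\gamma)\abs{\log\eps}\) at leading order; the number \(\Esing(\gamma)\) is the \emph{singular energy} of \(\gamma\). In three dimensions the singular energy becomes a line tension. This has been proved for minimisers of the Landau--de Gennes energy by Canevari \cite{Canevari}, in the sense of \(\Gamma\)--convergence for abelian fundamental groups by Canevari and Orlandi \cite{CO}, and for minimisers with a finite fundamental group by Bulanyi, Van Schaftingen and Van Vaerenbergh \cite{BVV} for the \(p\)--energy and by Canevari, Fu and Wang \cite{CFW1,CFW2} for \(E_\eps\).

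The motion of line defects under \eqref{eq_flow} is understood when \(\N=\Sset^1\). Jerrard and Soner \cite{JS} and Lin \cite{Lin} have obtained the curvature flow as long as it is smooth, and Bethuel, Orlandi and Smets \cite{BOS}, following Ambrosio and Soner \cite{AS}, have obtained a Brakke flow for all times. We know of no such result for \(\Rset P^2\), and of none in which line defects meet at junctions. The existing tools run into three difficulties. The \(\eta\)--ellipticity theorem of \cite{BOS} fails in the presence of point defects. The Jacobian has no counterpart that records non-abelian charges. Finally, the squared distance to a network is not smooth near a junction. For \emph{interfaces}, where \(\N\) is a finite set, the motion of networks has been derived formally in \cite{BR}, under an assumption of convergence of the energies in \cite{LS}, and for a particular class of potentials in \cite{FM}.

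\medskip

The purpose of this work is to derive the law of motion for an arbitrary manifold \(\N\). We start from data whose energy concentrates on a network \(\Gamma_0\), with edges \(e\) carrying charges \(\gamma_e\). We prove (Theorem~\ref{thm_main}) that
\[
\frac{e_\eps(u_\eps(t))}{\abs{\log\eps}}\dif x\ \longrightarrow\ \sum_e\Esing(\gamma_e)\,\mathcal H^1\llcorner e_t ,
\]
where each edge \(e_t\) moves with a normal velocity equal to its curvature vector, and where the unit tangents at each junction satisfy
\[
\Esing(\gamma_1)\,\tau_1+\Esing(\gamma_2)\,\tau_2+\Esing(\gamma_3)\,\tau_3=0 .
\]
The convergence holds as long as this motion is smooth, and it continues past the extinction of isolated components (Corollary~\ref{cor_extinction}). Other changes of topology are not treated.

Nothing is assumed on the fundamental group of \(\N\), on its curvature, on its harmonic spheres or on the symmetries of \(F\). The tangent cones at the initial junctions are required to solve a homotopical Plateau problem like the one in \cite{BVV} (Definition~\ref{def_minimising}). We check this condition for every junction of three systolic charges, in every manifold (Proposition~\ref{prop_systolic}).

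For the proof, we transport the solution back to \(\Gamma_0\) by an isotopy, and we put a weight on the energy in such a way that \(\Gamma_0\) becomes a network of geodesics. This produces a Ginzburg--Landau energy with a matrix of coefficients \(a_t\). Up to an error which is quadratic in the distance to \(\Gamma_0\), its growth rate is at most the energy with coefficients \(\partial_ta_t\). The main observation is that the coefficients which are isotropic across \(\Gamma_0\) and make it geodesic are described by \emph{linear} conditions, and that the mass of \(\Gamma_0\) depends linearly on them (Lemma~\ref{lem_linear}). A sharp \emph{lower} bound for the coefficients \(a_t-\sigma\partial_ta_t\) thus gives a sharp \emph{upper} bound on the growth rate, and Gronwall's lemma applies. No regularity theory, and no evolution equation for the defects at fixed \(\eps\), is needed.

The lower bound is obtained in two steps. We bound the energy from below by the mass of polyhedral networks (Proposition~\ref{prop_lower}), starting from the planar estimate of \cite{MRV}. We then show that a geodesic network with minimising junctions has least mass once the distance to it is penalised quadratically (Proposition~\ref{prop_geodesic}).

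Several ingredients have earlier origins. Quadratic weights appear in \cite{JS,Lin}, and Jerrard \cite{Jerrard} has combined them with adapted coordinates and topological lower bounds for wave equations. Velocity fields that are rigid at junctions are part of the gradient flow calibrations of Fischer, Hensel, Laux and Simon \cite{FHLS}. Minimality under a penalisation is in the spirit of White \cite{White94}.

\section{Charged networks and their motion}

\subsection{Singular energy and mass}
For \(\gamma\in\mathcal C(\Sset^1,\N)\), let \(\lambda(\gamma)\) be the least length in the free homotopy class of \(\gamma\). The loops \(\gamma_1,\dotsc,\gamma_k\) form a \emph{topological resolution} of \(\gamma\) when \(\gamma\) has a continuous extension to a disc with \(k\) holes, with these loops as boundary values on the holes. The singular energy \(\Esing(\gamma)\) is the infimum of \(\sum_i\lambda(\gamma_i)^2/4\pi\) over all topological resolutions \cite[\S2]{MRV}. It is invariant under homotopies and under reversal of the orientation. It vanishes on contractible loops, and on the other loops it is at least
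\[
m_0\defeq\frac{\sys(\N)^2}{4\pi}>0,
\]
where the systole \(\sys(\N)\) is the least length of a noncontractible loop. It is also \emph{subadditive}: \(\Esing(\gamma)\le\sum_i\Esing(\gamma_i)\) for every topological resolution.

\begin{definition}
A \emph{network} in an open set \(O\) is a relatively closed, locally finite union \(S\) of points and of simple arcs of finite length. The arcs are embedded \(\mathcal C^1\) curves away from their endpoints, and meet the rest of \(S\) only at their endpoints. The network is \emph{polyhedral} if its arcs are segments.

A \emph{charged network} is a pair \((S,w)\) with \(w\in\mathcal C(O\setminus S,\N)\). The \emph{charge} \(\gamma_e\) of an arc \(e\) is the restriction of \(w\) to a small meridian circle of \(e\), and its \emph{weight} is \(m_e\defeq\Esing(\gamma_e)\). The \emph{mass} in a set \(A\) is
\[
\Mass(S,w;A)\defeq\sum_e m_e\,\mathcal H^1(e\cap A).
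\]
\end{definition}

For a symmetric matrix \(a\), we write \(a[\xi]\defeq\xi\cdot a\xi\) and \(a[Dv]\defeq\sum_{i,j}a^{ij}\partial_iv\cdot\partial_jv\). If \(a\) is a positive definite field of matrices, then \(\int a[Dv]/2\) is the Dirichlet energy for the Riemannian metric \(\cof a=(\det a)\,a^{-1}\). Accordingly, with \(\tau\) denoting the unit tangent, we set
\[
\Mass_a(S,w)\defeq\sum_e m_e\int_e\sqrt{(\cof a)[\tau]}\dif\mathcal H^1 .
\]

\subsection{Regular networks and minimising junctions}
A charged network \((\Gamma,w)\) in an open set \(O_0\subset\Omega\) is \emph{regular} under the following conditions. The set \(\Gamma\) is a finite union of smooth compact curves of positive weight, called \emph{edges}, which may be closed. They are embedded and disjoint except at their endpoints, called \emph{junctions}. Exactly three ends of edges meet at each junction, and their outgoing unit tangents are distinct and satisfy
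\begin{equation}\label{eq_balance}
m_1\tau_1+m_2\tau_2+m_3\tau_3=0 .
\end{equation}
These tangents are then coplanar and pairwise linearly independent, and their angles are determined by the weights.

Let \(p\) be a junction and let \(Y\defeq\bigcup_i[0,+\infty)\tau_i\) be its tangent cone. Let \(\Phi\) be a \(\mathcal C^1\) chart near \(p\) which sends \(\Gamma\) to \(Y\) and for which \(D\Phi(p)\) is a positive multiple of the identity; one is constructed in the proof of Proposition~\ref{prop_transport}. The \emph{link} of \(w\) at \(p\) is the homotopy class of the map \(x\in\Sset^2\setminus Y\mapsto w(\Phi^{-1}(rx))\), for \(r\) small. It does not depend on \(\Phi\), since a change of charts \(\Theta\) is joined to a dilation by the maps \(\Theta(s\,\cdot)/s\), which preserve the complement of \(Y\).

\begin{definition}\label{def_minimising}
The junction \(p\) is \emph{minimising} if
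\[
\Mass(S,w';B_r)\ge(m_1+m_2+m_3)\,r
\]
for every \(r>0\) and every charged network \((S,w')\) in \(\Rset^3\) that coincides, outside a compact subset of \(B_r\), with \(Y\) and with the \(0\)--homogeneous extension of a map in the link of \(w\) at \(p\).
\end{definition}

A straight line always has the analogous property. This is seen by slicing \(S\) with the planes orthogonal to the line and using the subadditivity of \(\Esing\).

\begin{definition}
A \emph{smooth motion by curvature} of a regular charged network \((\Gamma,w)\) is a family \((\Gamma_t)_{t\in[0,T]}\) of networks such that \(\Gamma_0=\Gamma\) and
\begin{enumerate}[(i)]
\item the edges \(e_t\) have regular parametrisations that are smooth in space and time up to the endpoints, and they remain embedded with the same incidence relations,
\item the normal velocity of each edge is its curvature vector \(\kappa\),
\item the condition \eqref{eq_balance} holds at each junction at all times, with the initial weights.
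\end{enumerate}
We then set \(\mu(t)\defeq\sum_e m_e\mathcal H^1\llcorner e_t\).
\end{definition}

We refer to \cite{BR,GMP} for the existence and the regularity of such motions.

\subsection{Topology of a sequence of maps}
We fix a sequence \(\eps_n\to0\), and we write \(L_n\defeq\abs{\log\eps_n}\) and \(E_n\defeq E_{\eps_n}\). We also fix \(\delta>0\) such that the nearest-point retraction \(\Pi\) onto \(\N\) is smooth on the closed \(\delta\)--neighbourhood of \(\N\).

A map with energy \(o(L_n)\) can have many small defects, so we read its topology on most curves only. This is a variant of the ideas of \cite{White88,Almeida}.

\begin{definition}
A \emph{random graph} in an open set \(U\) is a random map \(\iota\) from a fixed finite graph \(G\) into a fixed compact subset of \(U\), with a fixed Lipschitz constant, such that the laws of the points \(\iota(\xi)\), \(\xi\in G\), have uniformly bounded densities.

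A map \(v\) \emph{matches} \(w\) on \(\iota\) if \(\dist(v\circ\iota,\N)<\delta\) on \(G\) and \(\Pi\circ v\circ\iota\) is homotopic to \(w\circ\iota\). A sequence \((v_n)\) \emph{carries the topology} of \(w\in\mathcal C(O_0\setminus\Gamma,\N)\) if, for every random graph \(\iota\) in \(O_0\setminus\Gamma\), the probability that \(v_n\) matches \(w\) on \(\iota\) tends to \(1\).
\end{definition}

This holds in particular when \(v_n\to w\) locally uniformly in \(O_0\setminus\Gamma\).

For a random graph and \(f\ge0\), Fubini's theorem gives \(\mathbb E\int_Gf\circ\iota\le C\int_Uf\). Moreover, for \(r\le1\) and \(f\) locally Lipschitz,
\begin{equation}\label{eq_random}
\mathbb P\bigl(\iota(G)\cap B_r(x)\ne\emptyset\bigr)\le Cr^2,
\qquad
\mathbb E\sup_G\abs{f\circ\iota}^2\le C\norm f_{L^2(U)}\norm f_{W^{1,2}(U)} .
\end{equation}
The first estimate follows by considering an \(r\)--net of \(G\), and the second from the one-dimensional Sobolev inequality on each edge of \(G\).

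\subsection{Convergence to the motion by curvature}
Given solutions \(u_n\) of \eqref{eq_flow} with \(\eps=\eps_n\), we define the measures
\[
\mu_n(t)\defeq L_n^{-1}e_{\eps_n}(u_n(t))\dif x .
\]
Narrow convergence means convergence against bounded continuous functions.

\begin{theorem}\label{thm_main}
Let \((\Gamma,w)\) be a regular charged network whose junctions are minimising, and let \((\Gamma_t)_{t\in[0,T]}\) be a smooth motion by curvature of \((\Gamma,w)\). Assume that \((u_n(0))\) carries the topology of \(w\) and that \(\mu_n(0)\to\mu(0)\) narrowly. Then, whenever \(t_n\to t\) in \([0,T]\),
\[
\mu_n(t_n)\to\mu(t)=\sum_e\Esing(\gamma_e)\,\mathcal H^1\llcorner e_t\qquad\text{narrowly}.
\]
Moreover, there is a smooth isotopy \((\Psi_t)_{t\in[0,T]}\) of \(\Omega\) such that, for each \(t\), \(\Psi_t(\Gamma)=\Gamma_t\) and \((u_n(t)\circ\Psi_t)\) carries the topology of \(w\).
\end{theorem}

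The theorem follows from a stability estimate which allows a small excess of energy (Proposition~\ref{prop_stability}). This estimate also handles the disappearance of components.

\begin{corollary}\label{cor_extinction}
Let the assumptions of Theorem~\ref{thm_main} hold on every compact subinterval of \([0,T_*)\). Assume that \(\Gamma_t=\Gamma_t'\cup\Gamma_t''\) with \(\inf_{t<T_*}\dist(\Gamma_t',\Gamma_t'')>0\), that the length of \(\Gamma_t''\) tends to \(0\) as \(t\to T_*\), and that \((\Gamma_t')\) extends to a smooth motion by curvature on \([0,T]\), with \(T\ge T_*\). Then for \(t\in[T_*,T]\), \(\mu_n(t)\) converges narrowly to the weighted length measure of \(\Gamma_t'\).
\end{corollary}

\section{Lower bounds}

From now on, \((\Gamma,w)\) is a fixed regular charged network in \(O_0\), and all maps into \(\Rset^\nu\) take their values in \(\bar B_R\).

\subsection{Lower bound on discs}
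We rely on the following result \cite[Theorem~5.1]{MRV}, which is due to Sandier \cite{Sandier} for the circle. If \(B\subset\Rset^2\) is a disc, if \(K\subset B\) is compact with Hausdorff content \(\mathcal H^1_\infty(K)>0\), and if \(v\in W^{1,2}(B\setminus K,\N)\), then
\begin{equation}\label{eq_MRV}
\int_{B\setminus K}\frac{\abs{Dv}^2}2\ge\Esing(v|_{\partial B})\log\frac{\dist(K,\partial B)}{2\mathcal H^1_\infty(K)} .
\end{equation}
We denote the unit disc by \(\Disc\). Energies on its boundary are computed with the tangential derivative.

\begin{lemma}\label{lem_disc}
There exist \(\sigma_0\in(0,\delta/10)\) and \(c,C>0\) with the following property. Let \(\eps\in(0,1)\), \(\sigma\in(0,\sigma_0]\) and \(\Lambda>0\), and let \(u\) be Lipschitz on \(\bar\Disc\). If \(E_\eps(u;\Disc)+E_\eps(u;\partial\Disc)\le\Lambda\) and \(\eps\Lambda\le c\sigma^3\), then \(\dist(u,\N)<\sigma\) on \(\partial\Disc\) and
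\[
\Esing(\Pi\circ u|_{\partial\Disc})\log\frac{c\sigma^3}{\eps\Lambda}\le E_\eps(u;\Disc)+C\sigma\Lambda .
\]
\end{lemma}

\begin{proof}
Set \(d\defeq\dist(u,\N)\). By \eqref{eq_F}, we have \(d^2+d\abs{Dd}\le C\eps\,e_\eps(u)\). Hence \(d^2\le C\eps\Lambda<\sigma^2/4\) on \(\partial\Disc\) if \(c\) is small. The function \(f\defeq\min\{1,(2d/\sigma-1)_+\}\) is thus compactly supported in \(\Disc\). By the boxing inequality, the set \(K\defeq\{d\ge\sigma\}\) satisfies
\[
\mathcal H^1_\infty(K)\le C\int_\Disc\abs{Df}\le\frac{C\eps\Lambda}{\sigma^2}.
\]
If this content vanishes, we add an arbitrarily small disc to \(K\). We extend \(u\) to \(B_{1+\sigma}\) by \(u(x/\abs x)\), which adds at most \(\sigma\Lambda\) to the Dirichlet energy. Since \(\abs{D(\Pi\circ u)}\le(1+C\sigma)\abs{Du}\) outside \(K\), the conclusion follows from \eqref{eq_MRV}.
\end{proof}

Taking \(\sigma=\sigma_0\) and making a bi-Lipschitz change of variables, we get a rough form of the lemma on the unit square \(Q\). If \(\eps\) is small and \(\Lambda\defeq E_\eps(u;Q)+E_\eps(u;\partial Q)\le\eps^{-1/2}\), then
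\begin{equation}\label{eq_rough}
\dist(u,\N)<\sigma_0\ \text{ on }\partial Q\qquad\text{and}\qquad\Esing(\Pi\circ u|_{\partial Q})\le\frac{C_1\Lambda}{\abs{\log\eps}} .
\end{equation}

\subsection{Persistence of the topology}

\begin{lemma}\label{lem_persistence}
For every random graph \(\iota\) in an open set \(U\subset O_0\setminus\Gamma\), there exists \(C>0\) with the following property. Let \(\beta>0\), and let \((v_n(t))_{t\in[s_n,t_n]}\) be smooth maps, continuous in \(t\) for the locally uniform convergence, such that \(E_n(v_n(t);U)\le\beta L_n\) for all \(t\). If \(v_n(s_n)\) matches \(w\) on \(\iota\) with probability tending to \(1\), then
\[
\liminf_{n\to\infty}\mathbb P\bigl(v_n(t_n)\text{ matches \(w\) on \(\iota\)}\bigr)\ge1-C\beta .
\]
\end{lemma}

\begin{proof}
By Ascoli's theorem, the probability space splits into finitely many events on each of which all the maps \(\iota\) are as close to each other as we wish. Conditioning on an event of positive probability gives again a random graph. We can thus assume that for two independent samples \(\iota,\iota'\), the homotopy
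\[
H(\xi,\theta)\defeq(1-\theta)\iota(\xi)+\theta\iota'(\xi)
\]
takes its values in \(U\). In particular, the homotopy class of \(w\circ\iota\) is not random. Since either \(\theta\) or \(1-\theta\) is at least \(1/2\), the points \(H(\xi,\theta)\) have uniformly bounded densities.

The set \(G\times[0,1]\) is a finite union of squares. The expected energy of \(v_n(t)\circ H\) on these squares and on their boundaries is at most \(C\beta L_n\). By Markov's inequality, this energy is less than \(m_0L_n/C_1\) with probability at least \(1-C'\beta\). When this happens and \(n\) is large, \eqref{eq_rough} shows that \(\Pi\circ v_n(t)\circ H\) is defined and contractible on the boundary of each square. The maps \(\Pi\circ v_n(t)\circ\iota\) and \(\Pi\circ v_n(t)\circ\iota'\) are then homotopic.

For a homotopy class \(\alpha\) of maps from \(G\) to \(\N\), let \(p_\alpha(t)\) be the probability that \(\dist(v_n(t)\circ\iota,\N)<\delta\) on \(G\) and \(\Pi\circ v_n(t)\circ\iota\in\alpha\). We have proved that
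\[
\max_\alpha p_\alpha(t)\ge\sum_\alpha p_\alpha(t)^2\ge1-C'\beta .
\]
We can assume that \(C'\beta<1/2\). Each \(p_\alpha\) is lower semicontinuous by Fatou's lemma, so the sets \(\{p_\alpha>1/2\}\) form a partition of \([s_n,t_n]\) into relatively open sets. The dominant class is therefore independent of \(t\), and for large \(n\) it is the class of \(w\circ\iota\).
\end{proof}

\subsection{Lower bound by the mass}
Let \(O\subset O_0\) be an open neighbourhood of \(\Gamma\). A \emph{competitor in \(O\)} is a polyhedral charged network \((S,w')\) in \(O\) such that \(S\) is compact and \(w'=w\) outside a compact subset of \(O\).

\begin{proposition}\label{prop_lower}
For every such \(O\), there exist an open set \(U\Subset O\setminus\Gamma\), a random graph \(\iota\) in \(U\) and \(\beta>0\) with the following property. Let \((v_n)\) be smooth maps such that \(E_n(v_n;\Omega)=O(L_n)\) and such that, for large \(n\),
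\[
E_n(v_n;U)\le\beta L_n\qquad\text{and}\qquad\mathbb P(v_n\text{ matches \(w\) on \(\iota\)})\ge\tfrac34 .
\]
Then, for every continuous positive definite field \(a\) and every continuous function \(b>0\),
\[
\liminf_{n\to\infty}\frac1{L_n}\int_\Omega\Bigl(\frac{a[Dv_n]}2+b\,\frac{F(v_n)}{\eps_n^2}\Bigr)\ge\inf\bigl\{\Mass_a(S,w'):(S,w')\text{ is a competitor in }O\bigr\}.
\]
\end{proposition}

We first replace the maps by charged networks, with a constant which is not sharp. The use of a generic grid comes from Alberti, Baldo and Orlandi \cite{ABO} (see also \cite{CO}).

\begin{lemma}\label{lem_grid}
Let \(U_1\Subset U\) be open sets and let \((v_n)\) be smooth maps with \(E_n(v_n;\Omega)=O(L_n)\). For large \(n\), there exist finite polyhedral charged networks \((S_n,w_n)\) in \(\Omega\), all of whose segments have positive weight, such that
\begin{enumerate}[(i)]
\item \(\Mass(S_n,w_n;\Omega)\) is bounded, and \(\Mass(S_n,w_n;U_1)\le C_2E_n(v_n;U)/L_n\), where \(C_2\) depends only on \(F\),
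\item for every random graph \(\iota\), with probability tending to \(1\), \(\iota(G)\) avoids \(S_n\) and \(v_n\) matches \(w_n\) on \(\iota\).
\end{enumerate}
\end{lemma}

\begin{proof}
Take a cubical grid whose mesh \(h\in[\eps_n^{1/4},2\eps_n^{1/4}]\) is the inverse of an integer. Let \(I_n\) be the multilinear interpolation of the values of \(v_n\) at the vertices. For each face \(f\), set
\[
\Lambda_f\defeq\int_fe_{\eps_n}(v_n)+h\int_{\partial f}e_{\eps_n}(v_n).
\]
By averaging over the translations of the grid, we can assume that
\[
h\sum_f\Lambda_f\le CL_n,\qquad h\sum_{f\subset U}\Lambda_f\le CE_n(v_n;U),\qquad\int_\Omega\abs{v_n-I_n}^2\le Ch^2L_n .
\]
The first bound gives \(\int_\Omega\abs{DI_n}^2\le CL_n\) and \(\Lambda_f\le(\eps_n/h)^{-1/2}\). By scaling, \eqref{eq_rough} applies to every face. Hence \(\dist(v_n,\N)<\sigma_0\) on all the edges, and \(\Esing(\Pi\circ v_n|_{\partial f})\le C\Lambda_f/L_n\).

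We call an edge \emph{tame} if the oscillation of \(v_n\) on it is less than \(\sigma_0\), and we call a face or a cube tame if all its edges are tame. A face which is not tame has \(\Lambda_f\ge\sigma_0^2/2\). At most \(CL_n/h\) cubes are thus not tame.

On the tame cells, \(I_n\) is within distance \(4\sigma_0\) of \(\N\), and we set \(w_n\defeq\Pi\circ I_n\). On the other edges we set \(w_n\defeq\Pi\circ v_n\). On each edge, \(w_n\) is then homotopic to \(\Pi\circ v_n\) with fixed endpoints. On each remaining face, we extend \(w_n\) continuously if this is possible, and radially from the centre otherwise. On each remaining cube, we extend it radially from the centre. A face with a noncontractible boundary produces two segments of length \(h/2\) and of weight at most \(C\Lambda_f/L_n\). This proves (i).

By \eqref{eq_random}, the probability that \(\iota(G)\) meets a cube which is not tame is at most \(CL_nh\), and \(\mathbb E\sup_G\abs{(v_n-I_n)\circ\iota}^2\le CL_nh\). Since \(L_nh\to0\), with probability tending to \(1\) we have \(\abs{v_n-w_n}\le5\sigma_0<\delta\) on \(\iota(G)\). The retraction by \(\Pi\) of the linear homotopy proves (ii).
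\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_lower}]
\emph{Step 1. The boundary condition.}
Let \(\Sigma\) be the boundary of a smooth open neighbourhood of \(\Gamma\) which is compactly contained in \(O\). Let \(\mathbf n\) be its unit normal and \(\pi_\Sigma\) the nearest-point projection onto it. We choose \(s_0>0\) and \(U_1\Subset U\Subset O\setminus\Gamma\) such that the parallel surfaces \(\Sigma_s\), \(\abs s\le s_0\), are smooth and contained in \(U_1\). Let \(G\) be the \(1\)--skeleton of a smooth triangulation of \(\Sigma\), and define
\[
\iota(\xi)\defeq y+s\,\mathbf n(y),\qquad y=\pi_\Sigma(\xi+z),
\]
where \((s,z)\) is uniformly distributed in the product of \((-s_0,s_0)\) and a small ball. This is a random graph, and \(\iota(G)\) is the \(1\)--skeleton of a triangulation of \(\Sigma_s\). We set \(\beta\defeq m_0s_0/(2C_2)\).

Let \((S_n,w_n)\) be given by Lemma~\ref{lem_grid}, and let \(\mm_n\defeq\Mass(S_n,w_n;\cdot)\). We pass to a subsequence along which the lower limit in the statement is a limit, \(\mm_n\) converges weakly to a measure \(\mm\), and
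\[
L_n^{-1}\bigl(a[Dv_n]/2+bF(v_n)/\eps_n^2\bigr)\dif x
\]
converges weakly to a measure \(\mu\).

The length of \(S_n\cap U_1\) is at most \(s_0/2\), so \(\Sigma_s\) meets \(S_n\) with probability at most \(1/4\). Hence, with probability at least \(1/2-o(1)\), the surface \(\Sigma_s\) avoids \(S_n\) and \(w_n\circ\iota\) is homotopic to \(w\circ\iota\). The set of pairs \((s,z)\) for which this holds for infinitely many \(n\) has positive probability. We fix such a pair with \(\mm(\Sigma_s)=0\), and we keep only those indices \(n\).

Let \(O'\) be the neighbourhood of \(\Gamma\) bounded by \(\Sigma_s\). A polyhedral charged network on \(O'\) which agrees with \(w_n\) near \(\Sigma_s\) extends to a competitor with the same mass. Indeed, in a thin collar outside \(O'\) we use the homotopy between \(w_n\) and \(w\) over \(\iota(G)\), and we fill each prism over a triangle by a map with one singular point. It thus suffices to modify \((S_n,w_n)\) inside \(O'\) so that its mass \(\Mass_a\) in \(O'\) is asymptotically at most \(\mu(O')\), up to an arbitrarily small error.

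\medskip\noindent
\emph{Step 2. Decomposition of \(\mm\).}
We use the density, rectifiability and projection theorems for sets and measures, for which we refer to \cite{Mattila}. The set where the upper \(1\)--dimensional density of \(\mm\) is infinite is \(\mathcal H^1\)--negligible. The set where it is positive and finite is \(\sigma\)--finite for \(\mathcal H^1\), and \(\mm\ll\mathcal H^1\) on it. We can thus write \(O'=Z_0\cup Z_{\mathrm r}\cup Z_{\mathrm u}\), where
\begin{itemize}
\item \(\mm\) has density zero on \(Z_0\),
\item \(Z_{\mathrm r}\) is countably rectifiable and \(\mm\llcorner Z_{\mathrm r}=\vartheta\,\mathcal H^1\llcorner Z_{\mathrm r}\), with \(0<\vartheta<+\infty\),
\item \(Z_{\mathrm u}\) is \(\sigma\)--finite and purely unrectifiable.
\end{itemize}
By the Besicovitch--Federer theorem, there is an orthonormal frame such that, locally, the projections of \(Z_{\mathrm u}\) on its three axes are negligible. Let \(Q_r(x)\) be the closed cube of centre \(x\) and half-side \(r\) in this frame.

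We fix a small \(\theta>0\); in what follows, \(C\) depends only on \(a\) and \(O'\). We claim that \(\mm\)--almost every \(x\in O'\) is the centre of arbitrarily small cubes \(Q=Q_r(x)\) with \(\mm(\partial Q)=0\) and with the following property. For large \(n\), one can modify \((S_n,w_n)\) inside a convex set \(K_n\subset Q_{r+o(1)}(x)\) in such a way that
\begin{equation}\label{eq_claim}
\limsup_{n\to\infty}\bigl(\text{new mass \(\Mass_a\) in }Q\cup K_n\bigr)\le(1+C\theta)\mu(Q)+C\theta\,\mm(Q).
\end{equation}

Assume that the claim holds. By the Besicovitch--Vitali covering theorem, finitely many disjoint such cubes in \(O'\) cover \(O'\) up to a set of \(\mm\)--measure at most \(\theta\). We modify the network in each of them and leave the rest as it is. Since \(\mm(\partial O')=0\), the upper limit of the resulting masses is at most \((1+C\theta)\mu(O')+C\theta(\mm(O')+1)\). The proposition follows by letting \(\theta\to0\).

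\medskip\noindent
\emph{Step 3. The claim on \(Z_0\cup Z_{\mathrm u}\).}
If \(S_n\) crosses a surface at finitely many interior points of its segments, we call \emph{weight} of the surface the sum of the weights at these points. It is either \(0\) or at least \(m_0\). \emph{Coning} in a convex body \(K\) consists in replacing the map by the extension of its values on \(\partial K\) which is constant along the rays from an interior point. The new mass in \(K\) is at most \(\diam K\) times the weight of \(\partial K\).

Set \(f(r)\defeq\mm(Q_r(x))\). If \(f\) is differentiable at \(r\), then \(\mm(\partial Q_r(x))=0\). Moreover, the coarea inequality on \(S_n\) and a diagonal argument give radii \(r_n\to r\) such that the weight of \(\partial Q_{r_n}(x)\) is at most \(f'(r)+o(1)\). We cone in \(K_n\defeq Q_{r_n}(x)\). The left-hand side of \eqref{eq_claim} is then at most \(Crf'(r)\), and it vanishes if \(f'(r)<m_0\).

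If \(x\in Z_0\), then \(f(r)=o(r)\), so that \(f'(r)<m_0\) for some arbitrarily small \(r\). This proves the claim on \(Z_0\).

For \(\mm\)--almost every \(x\in Z_{\mathrm u}\), the function \(g(r)\defeq\mm(Q_r(x)\setminus Z_{\mathrm u})\) satisfies \(g(r)=o(f(r))\). Also \(f(2\rho)\le16f(\rho)\) for some arbitrarily small \(\rho\), since otherwise \(f(\rho)=O(\rho^4)\), which happens only on an \(\mm\)--negligible set. By the choice of the frame, \(f'=g'\) almost everywhere. For such a small \(\rho\), there is thus \(r\in(\rho,2\rho)\) with
\[
rf'(r)\le2g(2\rho)\le\theta f(\rho)\le\theta f(r).
\]
This proves the claim on \(Z_{\mathrm u}\).

\medskip\noindent
\emph{Step 4. The claim on \(Z_{\mathrm r}\).}
At \(\mm\)--almost every \(x\in Z_{\mathrm r}\), the blow-ups of \(\mm\) converge to \(\vartheta=\vartheta(x)\) times the length measure on a line. We take linear coordinates \((y,z)\in\Rset^2\times\Rset\) centred at \(x\), which are orthonormal for \(\cof a(x)\) and in which the line is \(\{y=0\}\). In these coordinates, \(a(x)[Dv]\) times the Euclidean volume element becomes \(\abs{Dv}^2\dif y\dif z\).

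Let \(r\) be small, with \(\mm(\partial Q_r(x))=0\), and let \(\{y=0,\ \abs z\le\ell\}\) be the part of the line in \(Q=Q_r(x)\). Then \(\vartheta\ell\le C\mm(Q)\). By convexity, \(Q\) contains the cylinder
\[
\{\abs y\le2c\theta\ell,\ \abs z\le(1-\theta)\ell\},
\]
for some \(c>0\) depending only on \(a\) and \(O'\). The part of this cylinder where \(\abs y\ge c\theta\ell\) has \(\mm\)--measure \(o(r)\). For \(r\) small and \(n\) large, we therefore have the following facts.
\begin{enumerate}[(a)]
\item There is \(\rho_n\in(c\theta\ell,2c\theta\ell)\) such that the surface \(\{\abs y=\rho_n,\ \abs z\le(1-\theta)\ell\}\) avoids \(S_n\). We denote by \(\gamma_n\) the restriction of \(w_n\) to one of its meridians.
\item Outside a set of heights \(z\) of measure at most \(\theta\ell\), the annulus \(\{c\theta\ell\le\abs y\le2c\theta\ell\}\times\{z\}\) avoids \(S_n\).
\item There are heights \(z_n^\pm\) with \((1-2\theta)\ell<\pm z_n^\pm<(1-\theta)\ell\) at which the discs \(\{\abs y\le\rho_n\}\) have weight at most \(C\vartheta\). By subadditivity, \(\Esing(\gamma_n)\le C\vartheta\).
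\end{enumerate}

Set \(K_n\defeq\{\abs y\le\rho_n,\ z_n^-\le z\le z_n^+\}\), and cut off from each end of \(K_n\) a piece of height \(\theta\ell\). In the middle part, we extend radially the values of \(w_n\) on the lateral surface; this creates one segment, with charge \(\gamma_n\). We then cone in the two end pieces, which have diameter at most \(C\theta\ell\) and boundaries of weight at most \(C\vartheta\). By the convergence of the blow-ups, the mass in \(Q\setminus K_n\) is at most \(C\theta\vartheta\ell\). Since \(a\) is continuous, the new mass \(\Mass_a\) in \(Q\) is at most
\begin{equation}\label{eq_newmass}
2\ell\,\Esing(\gamma_n)+C\theta\,\mm(Q).
\end{equation}

It remains to estimate \(\Esing(\gamma_n)\). Consider the circle \(\{\abs y=\rho\}\times\{z\}\), where \(\rho\in(c\theta\ell,2c\theta\ell)\), \(\abs z<(1-\theta)\ell\) and the origin of the parametrisation are chosen uniformly. This is a random graph. By (b), Lemma~\ref{lem_grid}(ii) and Markov's inequality, with probability at least \(1-3\theta\) the following holds for large \(n\): the map \(\Pi\circ v_n\) on the circle is homotopic to \(\gamma_n\), and the energies of \(v_n\) on the circle and on the disc that it bounds are \(O(L_n)\), uniformly. We apply Lemma~\ref{lem_disc} on such a disc with \(\sigma=1/L_n\). The radius and the coefficient of the potential only multiply \(\eps_n\) by a bounded factor, so the energy on the disc is at least \((\Esing(\gamma_n)-o(1))L_n\). Integrating in \(z\) and using again the continuity of \(a\), we get
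\[
(1-C\theta)\,2\ell\limsup_{n\to\infty}\Esing(\gamma_n)\le\mu(Q).
\]
Together with \eqref{eq_newmass}, this proves \eqref{eq_claim}.
\end{proof}

\section{Dependence of the mass on the coefficients}

\subsection{Admissible coefficients}
The weight that we will construct cannot be smooth at a rotating junction, and we need a slightly larger class of coefficients.

At each junction \(p\), we fix open circular cones \(V_1,V_2,V_3\) with vertex \(p\) and axes \(\tau_1,\tau_2,\tau_3\), whose closures meet only at \(p\). We also fix a smooth partition of unity \(\chi_1,\chi_2,\chi_3\) away from \(p\), homogeneous of degree \(0\) about \(p\), with \(\chi_i=1\) on \(V_i\). If \(r_0\) is small, then for \(x\in B_{r_0}(p)\),
\begin{equation}\label{eq_sectors}
\begin{aligned}
\dist(x,e_i)&\le C\dist(x,\Gamma)&&\text{if }x\in V_i,\\
\abs{x-p}&\le C\dist(x,\Gamma)&&\text{if }x\notin V_1\cup V_2\cup V_3,
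\end{aligned}
\end{equation}
where \(e_i\) is the end of an edge which is tangent to \(\tau_i\).

A field \(a\) on \(\Omega\) is \emph{sectorially smooth} if it is smooth away from the junctions, constant outside a compact set, and of the form \(\sum_i\chi_ia_i\) on each ball \(B_{r_0}(p)\), where the \(a_i\) are smooth on the closed ball and have the same \(1\)--jet at \(p\). A family of such fields is \emph{bounded} when the \(a_i\) on these balls, and the fields themselves outside the balls \(B_{r_0/2}(p)\), are bounded in every \(\mathcal C^k\) norm.

\begin{definition}
A sectorially smooth field \(a\) of symmetric matrices is \emph{admissible} if
\begin{enumerate}[({A}1)]
\item at each point of an edge, the restriction of \(a\) to the normal plane \(\tau^\perp\) is a multiple \(\lambda_a\) of the Euclidean form, and at each junction \(a\) is a multiple of the identity,
\item each edge is critical, under variations supported in its interior, for the Lagrangian
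\[
\mathcal L_a(x,\xi)\defeq\frac12\Bigl(\abs\xi\tr a(x)-\frac{a(x)[\xi]}{\abs\xi}\Bigr).
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem_linear}
The admissible fields form a vector space. If \(a\) is sectorially smooth, positive definite and satisfies \textup{(A1)}, then \textup{(A2)} holds if and only if the edges are geodesics of \(\cof a\). Moreover, for such a field,
\begin{equation}\label{eq_linear}
\Mass_a(\Gamma,w)=\sum_em_e\int_e\lambda_a\dif\mathcal H^1 .
\end{equation}
\end{lemma}

\begin{proof}
Both conditions are linear in \(a\). For a unit vector \(\xi\), the numbers \(\sqrt{(\cof a)[\xi]}\) and \(\mathcal L_a(x,\xi)\) are the geometric and the arithmetic means of the two eigenvalues of the restriction of \(a\) to \(\xi^\perp\). The difference of these two Lagrangians is thus nonnegative, and by (A1) it vanishes on the tangent vectors to the edges. Its differential vanishes there too, so both functionals have the same first variation along the edges. The identity \eqref{eq_linear} follows from the same description.
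\end{proof}

\subsection{Minimality of geodesic networks}
We set \(\eta\defeq\min\{\dist(\cdot,\Gamma),1\}^2\).

\begin{proposition}\label{prop_geodesic}
Assume that the junctions of \((\Gamma,w)\) are minimising. Let \(\mathcal A\) be a bounded family of uniformly positive definite admissible fields. There exist an open neighbourhood \(O\subset O_0\) of \(\Gamma\) and \(K_0>0\) such that, for every \(a\in\mathcal A\) and every competitor \((S,w')\) in \(O\),
\[
\Mass_{(1+K_0\eta)a}(S,w')\ge\Mass_a(\Gamma,w).
\]
\end{proposition}

\begin{proof}
Set \(g\defeq\cof a\), so that \(\cof((1+K_0\eta)a)=(1+K_0\eta)^2g\). By Lemma~\ref{lem_linear}, the edges are geodesics of \(g\). All the constants below are uniform for \(a\in\mathcal A\).

\medskip\noindent
\emph{Step 1. Cutting into stars.}
We mark a point on each closed edge, and we call \emph{vertices} the junctions and the marked points. We cut each edge near its middle, which for a closed edge is opposite to the marked point. Then \(\Gamma\) is a union of stars, each of which consists of a vertex \(p\) and of two or three half-edges, with \(g\)--lengths \(\ell_i\) and weights \(m_i\). A thin neighbourhood of \(\Gamma\) is cut accordingly by the small geodesic discs normal to the edges at the cut points. By Sard's theorem, we can choose these points so that \(S\) meets the discs at finitely many points.

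\medskip\noindent
\emph{Step 2. Flattening a star.}
Let \(p\) be a junction. Near the \(i\)-th half-edge, let \(g_i\) be the smooth metric equal to \(\cof a_i\) in \(B_{r_0}(p)\) and to \(g\) elsewhere. The half-edge is a geodesic of \(g_i\), which we prolong beyond \(p\). By (A1), \(g(p)=\lambda^2\,\mathrm{id}\) for some \(\lambda>0\). Let \(\Phi_i=s\tau_i+y\), with \(y\perp\tau_i\), be the Fermi coordinates of \(g_i\) along this geodesic, normalised by \(\Phi_i(p)=0\) and \(D\Phi_i(p)=\lambda\,\mathrm{id}\). We have
\[
D\Phi_i^{\mathsf T}D\Phi_i=g_i+O(\abs y^2).
\]
The three metrics \(g_i\) have the same \(1\)--jet at \(p\), and their Christoffel symbols at \(p\) vanish in each of the charts \(\Phi_i\). These charts have therefore the same \(2\)--jet at \(p\), that is, \(\Phi_i-\Phi_j=O(\abs{x-p}^3)\).

We define \(\Phi\defeq\sum_i\chi_i\Phi_i\) in \(B_{r_0}(p)\), and \(\Phi\defeq\Phi_i\) near the rest of the \(i\)-th half-edge. This map is of class \(\mathcal C^1\). In \(B_{r_0}(p)\), we have \(\Phi=\Phi_i\) and \(g=g_i\) on \(V_i\), whereas \(D\Phi-D\Phi_i\) and \(g-g_i\) are \(O(\abs{x-p}^2)\) everywhere. In view of \eqref{eq_sectors},
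\begin{equation}\label{eq_flat}
D\Phi^{\mathsf T}D\Phi=g+O(\eta).
\end{equation}
If \(p\) is a marked point, we take for \(\Phi\) the Fermi coordinates of \(g\), with \(\tau_2=-\tau_1\), and \eqref{eq_flat} holds as well.

The map \(\Phi\) sends the half-edges onto the segments \([0,\ell_i]\tau_i\). For small \(\rho\), it is a diffeomorphism from an open set \(O_p\) onto
\[
W\defeq B_\rho\cup\bigcup_i\bigl\{s\tau_i+y:0\le s<\ell_i,\ y\perp\tau_i,\ \abs y<\rho\bigr\}.
\]
The sets \(O_p\) are disjoint and compactly contained in \(O_0\). Together with the cutting discs, they cover the closure of a neighbourhood \(O\) of \(\Gamma\) which depends neither on \(a\) nor on the cuts. We extend \(w'\) by \(w\) outside \(O\).

\medskip\noindent
\emph{Step 3. Pinching the ends.}
Choose smooth nondecreasing functions \(\alpha_i\) on \([0,\ell_i]\) such that \(\alpha_i=0\) on \([0,\ell_i/2]\), \(\alpha_i<\pi/2\) on \([0,\ell_i)\) and \(\alpha_i(\ell_i)=\pi/2\). We set
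\[
P(s\tau_i+y)\defeq s\tau_i+y\cos\alpha_i(s)
\]
on the outer half of the \(i\)-th tube of \(W\), and \(P\defeq\mathrm{id}\) elsewhere. By the Cauchy--Schwarz inequality,
\[
\abs{DP\,(\dot s\tau_i+\dot y)}^2=\dot s^2+\abs{\dot y\cos\alpha_i-\alpha_i'\dot s\,y\sin\alpha_i}^2\le(1+C\abs y^2)(\dot s^2+\abs{\dot y}^2).
\]
With \eqref{eq_flat}, this shows that the diffeomorphism \(\Xi\defeq P\circ\Phi\) from \(O_p\) onto \(P(W)\) satisfies, for some \(K_0\),
\begin{equation}\label{eq_short}
\abs{D\Xi\,\xi}\le(1+K_0\eta)\sqrt{g[\xi]} .
\end{equation}

\medskip\noindent
\emph{Step 4. Comparison with the cone.}
The map \(\Xi\) collapses the cutting discs to the points \(\ell_i\tau_i\), and each ray from the origin meets the boundary of \(P(W)\) exactly once. The map \(w'\circ\Xi^{-1}\) extends continuously to this boundary minus the points \(\ell_i\tau_i\), where it equals \(w\circ\Xi^{-1}\). We extend it outside \(P(W)\) so that it is constant along the rays.

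We obtain a charged network in \(\Rset^3\), made of the closure of \(\Xi(S\cap O_p)\) and of the half-lines \([\ell_i,+\infty)\tau_i\). Outside \(P(W)\) the map is homogeneous. A radial homotopy through the values of \(w\circ\Xi^{-1}\) shows that its class is the link of \(w\) at \(p\). By Definition~\ref{def_minimising}, or by the minimality of straight lines if \(p\) is a marked point, the mass of \(\Xi(S\cap O_p)\) is at least \(\sum_im_i\ell_i\). We conclude by using \eqref{eq_short} and summing over the vertices.
\end{proof}

\section{Modulated energy of solutions}

In this section, \((\Gamma,w)\) and \((\Gamma_t)_{t\in[0,T]}\) are as in Theorem~\ref{thm_main}.

\subsection{Transport of the network}

\begin{proposition}\label{prop_transport}
There exist a smooth compactly supported vector field \(X_t\), whose flow \(\Psi_t\) maps \(\Gamma\) onto \(\Gamma_t\), and positive Lipschitz functions \(\varphi_t\), equal to \(1\) outside a fixed compact set, such that
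\begin{enumerate}[(i)]
\item \(\abs{\nabla\log\varphi_t-X_t}\le C\dist(\cdot,\Gamma_t)\),
\item the fields
\[
b_t\defeq(\varphi_t\circ\Psi_t)\det D\Psi_t,\qquad a_t\defeq b_t\,D\Psi_t^{-1}D\Psi_t^{-\mathsf T}
\]
are sectorially smooth and depend smoothly on \(t\), and \(a_t\) and \(\dot a_t\defeq\partial_ta_t\) are admissible.
\end{enumerate}
\end{proposition}

Here \(D\Psi_t^{-1}\) is the inverse of the matrix \(D\Psi_t\).

\begin{proof}
\emph{Step 1. A chart at a junction.}
Let \(c_i(s,t)\) be the parametrisations by arc length of the three edges issuing from a junction \(p_t\), extended smoothly to small \(s<0\). Let \(\tau_i\) be their tangents at \(s=t=0\). By \eqref{eq_balance}, the function
\[
q(s,t)\defeq c_3(s,t)-c_1\Bigl(-\frac{m_1s}{m_3},t\Bigr)-c_2\Bigl(-\frac{m_2s}{m_3},t\Bigr)+p_t
\]
vanishes to second order at \(s=0\). We can thus define a smooth function \(\tilde q\) by
\[
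\tilde q\Bigl(-\frac{m_1s}{m_3},t\Bigr)\defeq\frac{m_3^2\,q(s,t)}{m_1m_2s^2}.
\]
Near the origin of the plane spanned by the \(\tau_i\), we set
\[
\psi_t(x_1\tau_1+x_2\tau_2)\defeq c_1(x_1,t)+c_2(x_2,t)-p_t+x_1x_2\,\tilde q(x_1,t).
\]
Then \(\psi_t(s\tau_i)=c_i(s,t)\) for \(i=1,2,3\). Since the angles at the junction are constant, \(D\psi_t(0)\) is an isometry. Given an orthonormal basis \((\mathbf e,\mathbf e')\) of the plane, we define, for \(x\) in the plane and \(z\in\Rset\) small,
\[
\Theta_t(x+z\,\mathbf e\times\mathbf e')\defeq\psi_t(x)+z\,\partial_{\mathbf e}\psi_t(x)\times\partial_{\mathbf e'}\psi_t(x).
\]
The matrix \(D\Theta_t(0)\) is a rotation, and \(D\Theta_0(0)=\mathrm{id}\).

At a point \(s\tau_i\), let \(J\defeq\abs{\partial_{\mathbf e}\psi_t\times\partial_{\mathbf e'}\psi_t}\). The differential \(D\Theta_t\) maps \(\tau_i\) to the unit tangent \(\tau\) of the edge. Modulo \(\tau\), it maps the unit normal to \(\tau_i\) in the plane to a vector of length \(J\) tangent to the image of \(\psi_t\). It maps \(\mathbf e\times\mathbf e'\) to a vector of length \(J\) normal to this surface. The induced map from \(\Rset^3/\Rset\tau_i\) to \(\Rset^3/\Rset\tau\) is thus conformal; equivalently, \(D\Theta_t^{-\mathsf T}\) is conformal from \(\tau_i^\perp\) to \(\tau^\perp\).

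Differentiating in time, we see that the field \(X_t\defeq(\partial_t\Theta_t)\circ\Theta_t^{-1}\) has, near \(p_t\), the following property:
\begin{equation}\label{eq_conformal}
\begin{gathered}
\text{along \(\Gamma_t\), the form \(\xi\mapsto\xi\cdot DX_t\,\xi\) is a multiple of \(\abs\xi^2\) on \(\tau^\perp\),}\\
\text{and it vanishes identically at the junctions.}
\end{gathered}
\end{equation}
On the edges, the normal part of this field is \(\kappa\).

\medskip\noindent
\emph{Step 2. The vector field.}
We extend these fields along the edges as \(X_t=\kappa+(X_t\cdot\tau)\tau\). We choose the tangential part in the middle of each edge, smoothly in \(t\), so that
\begin{equation}\label{eq_circulation}
\int_{e_t}X_t\cdot\tau\dif\mathcal H^1=0 .
\end{equation}
Away from the junctions, we extend \(X_t\) so that it is constant on small normal discs; this extension satisfies \eqref{eq_conformal}. We glue the local extensions by a partition of unity. Since they agree on \(\Gamma_t\), the resulting differential on \(\Gamma_t\) is a convex combination of their differentials, and \eqref{eq_conformal} still holds. We finally cut the field off away from \(\Gamma_t\). It has the normal velocity of the edges and the velocity of the junctions, so its flow maps \(\Gamma\) onto \(\Gamma_t\).

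\medskip\noindent
\emph{Step 3. The weight.}
Along each edge, smoothly prolonged beyond its ends, let \(\pi\) be the local nearest-point projection, and set
\[
f_t(x)\defeq\int^{\pi(x)}X_t\cdot\tau\dif\mathcal H^1+X_t(\pi(x))\cdot(x-\pi(x)).
\]
The integral starts from an endpoint, or from a smoothly moving point if the edge is closed. By \eqref{eq_circulation}, \(f_t\) is well defined along closed edges and vanishes at all the endpoints. Moreover \(\nabla f_t=X_t\) on the edge.

Near a junction, this gives three smooth functions \(f_{t,i}\) which vanish at \(p_t\) and have gradient \(X_t(p_t)\) there. After reducing \(r_0\) if necessary, we define
\[
\varphi_t\circ\Psi_t\defeq\sum_i\chi_i\exp(f_{t,i}\circ\Psi_t)\quad\text{in }B_{r_0}(p),
\]
and \(\varphi_t\defeq\exp f_t\) near the rest of the edges. Further away, we interpolate with the constant \(1\). The three functions in the sum have the same \(1\)--jet at \(p\) for every \(t\). Hence \(a_t\), \(b_t\) and their time derivatives are sectorially smooth. On \(\Psi_t(V_i)\), the field in (i) is \(\nabla f_{t,i}-X_t\), which vanishes on the edge; elsewhere near \(p_t\) it is \(O(\abs{x-p_t})\). In view of \eqref{eq_sectors}, this proves (i).

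\medskip\noindent
\emph{Step 4. Admissibility.}
If \(\xi\) is normal to \(\Gamma\), then \(\xi_t\defeq D\Psi_t^{-\mathsf T}\xi\) is normal to \(\Gamma_t\), and \(\partial_t\abs{\xi_t}^2=-2\xi_t\cdot DX_t\,\xi_t\). The latter identity holds for every \(\xi\) at a junction. Since \(a_t[\xi]=b_t\abs{\xi_t}^2\), the property \eqref{eq_conformal} gives (A1).

The metric \(\cof a_t\) is the pull-back by \(\Psi_t\) of \(\varphi_t^2\) times the Euclidean metric. A curve is a geodesic of the latter if and only if its curvature vector is the normal part of \(\nabla\log\varphi_t\). This holds on \(\Gamma_t\), where \(\nabla\log\varphi_t=X_t\). By Lemma~\ref{lem_linear}, \(a_t\) satisfies (A2). Differentiating the linear conditions (A1) and (A2) in \(t\), we conclude that \(\dot a_t\) is admissible.
\end{proof}

\subsection{Stability estimate}
Let \(u_n\) be solutions of \eqref{eq_flow} with \(\eps=\eps_n\), and set \(v_n(t)\defeq u_n(t)\circ\Psi_t\). For any fields \(a\) and \(b\), we write
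\[
\mathcal G_n(a,b;t)\defeq\frac1{L_n}\int_\Omega\Bigl(\frac{a[Dv_n(t)]}2+b\,\frac{F(v_n(t))}{\eps_n^2}\Bigr).
\]
A change of variables gives
\[
\mathcal G_n(a_t,b_t;t)=\int_\Omega\varphi_t\dif\mu_n(t),\qquad M(t)\defeq\Mass_{a_t}(\Gamma,w)=\int_\Omega\varphi_t\dif\mu(t).
\]
Given \(K>0\), we define the second moment and the \emph{modulated energy} by
\[
\mathcal D_n(t)\defeq\mathcal G_n(\eta a_t,\eta b_t;t),\qquad
\mathcal E_n(t)\defeq\mathcal G_n(a_t,b_t;t)-M(t)+K\mathcal D_n(t).
\]

\begin{proposition}\label{prop_stability}
There exist \(K,C,\beta_0>0\), which depend only on \(F\), on \((\Gamma,w)\) and on its motion, with the following property. Let \(t_0\in[0,T]\) and \(\beta\in(0,\beta_0]\). If \((v_n(t_0))\) carries the topology of \(w\) and
\[
\limsup_{n\to\infty}\,\max\{\mathcal E_n(t_0),\mathcal D_n(t_0)\}\le\beta,
\]
then
\[
\limsup_{n\to\infty}\sup_{t\in[t_0,T]}\max\{\mathcal E_n(t),\mathcal D_n(t)\}\le C\beta .
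\]
\end{proposition}

The equation \eqref{eq_flow} enters through the next lemma.

\begin{lemma}\label{lem_growth}
For every \(K>0\), there exists \(C_K>0\) such that
\[
\mathcal E_n'(t)\le\mathcal G_n(\dot a_t,\dot b_t;t)-M'(t)+C_K\mathcal D_n(t).
\]
\end{lemma}

\begin{proof}
We drop the index \(n\) from \(u_n\), \(v_n\) and \(\eps_n\). Set
\[
\omega\defeq\varphi_t\,(1+K\eta\circ\Psi_t^{-1}),\qquad\zeta\defeq(\partial_tv)\circ\Psi_t^{-1}=\partial_tu+Du\,X_t .
\]
We differentiate \(\mathcal E_n+M=\mathcal G_n((1+K\eta)a_t,(1+K\eta)b_t;t)\). The derivatives of the coefficients contribute at most \(\mathcal G_n(\dot a_t,\dot b_t;t)+CK\mathcal D_n(t)\). After a change of variables, the derivative of \(v\) contributes \(L_n^{-1}\) times
\[
\int_\Omega\omega\Bigl(Du\cdot D\zeta+\frac{\nabla F(u)\cdot\zeta}{\eps^2}\Bigr)
=-\int_\Omega(\omega\,\partial_tu+Du\,\nabla\omega)\cdot\zeta
=-\int_\Omega\omega\,(\zeta+Du\,Z)\cdot\zeta,
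\]
where \(Z\defeq\nabla\log\omega-X_t\). We have integrated by parts and used \eqref{eq_flow}. The last expression is at most \(\frac14\int_\Omega\omega\abs{Du\,Z}^2\). By Proposition~\ref{prop_transport}(i) and since \(\abs{\nabla\eta}^2\le4\eta\), we have \(\abs Z^2\le C_K\,\eta\circ\Psi_t^{-1}\), and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_stability}]
We fix \(\bar\sigma>0\) so small that the fields
\[
a_t^\sigma\defeq a_t-\sigma\dot a_t,\qquad b_t^\sigma\defeq b_t-\sigma\dot b_t,\qquad t\in[0,T],\ \sigma\in\{0,\bar\sigma\},
\]
are uniformly positive. The fields \(a_t^\sigma\) form a bounded family of admissible fields. By \eqref{eq_linear},
\begin{equation}\label{eq_exact}
\Mass_{a_t^\sigma}(\Gamma,w)=M(t)-\sigma M'(t).
\end{equation}
Let \(O\) and \(K_0\) be given by Proposition~\ref{prop_geodesic} for this family, and let \(U\) and \(\iota\) be given by Proposition~\ref{prop_lower} for \(O\).

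Since \(\eta\) has a positive lower bound on \(U\), we have \(E_n(v_n(t);U)\le C\mathcal D_n(t)L_n\). By Lemma~\ref{lem_persistence}, there is thus \(\beta_1>0\) with the following property: if \(\mathcal D_n\le\beta_1\) on \([t_0,t_n]\), then the sequence \((v_n(t_n))\) satisfies the assumptions of Proposition~\ref{prop_lower}. The bound on the total energy holds at \(t_0\) by assumption, and at later times by monotonicity.

We take \(\beta_0<\beta_1\). For large \(n\), let \([t_0,T_n]\) be the largest subinterval of \([t_0,T]\) on which \(\mathcal D_n\le\beta_1\). We claim that for \(\sigma\in\{0,\bar\sigma\}\), uniformly in \(t\in[t_0,T_n]\),
\[
\mathcal G_n\bigl((1+K_0\eta)a_t^\sigma,(1+K_0\eta)b_t^\sigma;t\bigr)\ge M(t)-\sigma M'(t)-o(1).
\]
Otherwise this fails by a fixed amount along a subsequence of times \(t_n\to t\). The coefficients at \(t_n\) converge uniformly to those at \(t\), so this contradicts Propositions~\ref{prop_lower} and~\ref{prop_geodesic} and the identity \eqref{eq_exact}.

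We deduce that for some \(C_3\) independent of \(K\), and for \(\sigma\in\{0,\bar\sigma\}\),
\begin{equation}\label{eq_key}
\sigma\bigl(\mathcal G_n(\dot a_t,\dot b_t;t)-M'(t)\bigr)\le\mathcal G_n(a_t,b_t;t)-M(t)+C_3\mathcal D_n(t)+o(1).
\end{equation}
We now choose \(K\defeq C_3+1\). The cases \(\sigma=0\) and \(\sigma=\bar\sigma\) of \eqref{eq_key} give respectively
\[
\mathcal D_n\le\mathcal E_n+o(1)\qquad\text{and}\qquad\mathcal G_n(\dot a_t,\dot b_t;t)-M'(t)\le\bar\sigma^{-1}\mathcal E_n(t)+o(1).
\]
By Lemma~\ref{lem_growth}, we have \(\mathcal E_n'\le C_4\mathcal E_n+o(1)\) on \([t_0,T_n]\), with \(C_4\defeq\bar\sigma^{-1}+C_K\). By Gronwall's lemma, both \(\mathcal E_n\) and \(\mathcal D_n\) are at most \(e^{C_4T}\beta+o(1)\) on this interval. If \(e^{C_4T}\beta_0<\beta_1\), the continuity of \(\mathcal D_n\) shows that \(T_n=T\) for large \(n\).
\end{proof}

\subsection{Identification of the limit}

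\begin{lemma}\label{lem_identify}
Let \(t_n\to t\) in \([0,T]\). If \((v_n(t_n))\) carries the topology of \(w\), if \(\mathcal D_n(t_n)\to0\) and if \(\limsup_{n\to\infty}\mathcal E_n(t_n)\le0\), then \(\mu_n(t_n)\to\mu(t)\) narrowly.
\end{lemma}

\begin{proof}
The measures \(\mu_n(t_n)\) are bounded and tight. Let \(\mu_*\) be the narrow limit of a subsequence. It is carried by \(\Gamma_t\), and \(\int\varphi_t\dif\mu_*\le M(t)\).

Let \(\phi\) be a smooth compactly supported function with \(\abs\phi<1\), which vanishes near the junctions of \(\Gamma_t\) and whose normal derivatives vanish on \(\Gamma_t\). The edges of \(\Gamma_t\) are geodesics for the weight \((1+\phi)\varphi_t\), so the field \((1+\phi\circ\Psi_t)a_t\) is admissible. We apply Proposition~\ref{prop_geodesic} to this field. The assumptions of Proposition~\ref{prop_lower} hold for every neighbourhood \(O\), and the contribution of \(K_0\eta\) tends to \(0\). We get
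\[
\int(1+\phi)\varphi_t\dif\mu_*\ge\int(1+\phi)\varphi_t\dif\mu(t).
\]
Taking \(\phi=0\) gives \(\int\varphi_t\dif\mu_*=M(t)\). Using then both \(\phi\) and \(-\phi\), we find that \(\int\phi\,\varphi_t\dif\mu_*=\int\phi\,\varphi_t\dif\mu(t)\). Any small smooth function on \(\Gamma_t\) which vanishes near the junctions is the restriction of such a \(\phi\). Hence \(\mu_*=\mu(t)\) outside the junctions, and the equality of the weighted total masses excludes atoms at the junctions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The narrow convergence of \(\mu_n(0)\) implies that \(\mathcal E_n(0)\to0\) and \(\mathcal D_n(0)\to0\). We apply Proposition~\ref{prop_stability} with \(t_0=0\) and \(\beta\) arbitrarily small. It shows that the positive part of \(\mathcal E_n\) and \(\mathcal D_n\) tend to \(0\) uniformly on \([0,T]\). In particular, the energy of \(v_n(t)\) on any compact subset of \(O_0\setminus\Gamma\) is \(o(L_n)\), uniformly in \(t\). By Lemma~\ref{lem_persistence}, \((v_n(t_n))\) carries the topology of \(w\) for every sequence \((t_n)\) in \([0,T]\). We conclude by Lemma~\ref{lem_identify}.
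\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_extinction}]
If \(\Gamma_0'\) is empty, this follows from the monotonicity of the energy. Otherwise, we define \(\Psi_t\), \(v_n\), \(\mathcal E_n\) and \(\mathcal D_n\) from the motion of \(\Gamma_0'\) on \([0,T]\). We take for \(O_0\) a neighbourhood of \(\Gamma_0'\) so small that \(\Psi_t(O_0)\) avoids \(\Gamma_t''\) for \(t<T_*\).

Let \(t_0<T_*\). By Theorem~\ref{thm_main} and Lemma~\ref{lem_persistence}, \((v_n(t_0))\) carries the topology of \(w\), and the upper limits of \(\mathcal E_n(t_0)\) and \(\mathcal D_n(t_0)\) are at most \(C\mathcal H^1(\Gamma_{t_0}'')\). We apply Proposition~\ref{prop_stability} and Lemma~\ref{lem_persistence} from the time \(t_0\), with constants that do not depend on \(t_0\). Letting \(t_0\to T_*\), we obtain the assumptions of Lemma~\ref{lem_identify} at every \(t\in[T_*,T]\).
\end{proof}

\section{Computing some minimising junctions}

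\subsection{Systolic junctions}
A charge \(\gamma\) is \emph{systolic} when \(\lambda(\gamma)=\sys(\N)\); its weight is then \(m_0\).

\begin{proposition}\label{prop_systolic}
For every manifold \(\N\), a junction of a regular charged network at which the three charges are systolic is minimising.
\end{proposition}

When \(\pi_1(\N)\) is not abelian, a competitor need not be connected, since its components can hold together by being linked. We deal with this by passing to convex hulls.

\begin{proof}
For \(x_1,x_2,x_3\in\Rset^3\), set \(\St(x_1,x_2,x_3)\defeq\min_x\sum_i\abs{x-x_i}\). For a compact set \(A\), let \(\St(A)\) be the maximum of \(\St\) on \(A^3\). This quantity has three properties.
\begin{enumerate}[(a)]
\item If \(A\) is a connected finite union of arcs, then \(\St(A)\le\mathcal H^1(A)\). Indeed, any three points of \(A\) are joined within \(A\) by a possibly degenerate tripod.
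\item \(\St(\operatorname{conv}A)=\St(A)\), because \(\St\) is a convex function of \((x_1,x_2,x_3)\).
\item If \(A\) and \(A'\) have a common point \(x\), then \(\St(A\cup A')\le\St(A)+\St(A')\). Indeed, for \(x_1,x_2\in A\) and \(x_3\in A'\), we have \(\St(x_1,x_2,x_3)\le\St(x_1,x_2,x)+\abs{x-x_3}\).
\end{enumerate}

Let \((S,w')\) and \(r\) be as in Definition~\ref{def_minimising}, and let \(S'\) be the union of the arcs of positive weight in \(\bar B_r\). We replace each connected component of \(S'\) by its convex hull. As long as two of these sets meet, we replace them by the convex hull of their union. After finitely many steps, we get disjoint compact convex sets \(A_j\subset\bar B_r\) which cover \(S'\) and satisfy
\[
m_0\sum_j\St(A_j)\le m_0\,\mathcal H^1(S')\le\Mass(S,w';B_r).
\]

We claim that the three points \(r\tau_i\) lie in the same set \(A_j\). Otherwise, some \(A_j\) contains exactly one of them, say \(r\tau_1\). The boundary of a thin neighbourhood of \(A_j\) is a \(\mathcal C^1\) sphere which meets the arcs of positive weight at a single point, on the half-line \((r,+\infty)\tau_1\). After a small generic translation, it avoids the endpoints of the arcs and the isolated points of \(S\), and it crosses the arcs of weight zero transversally at finitely many points. By subadditivity \(m_1=0\), which is a contradiction.

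Since \(\tau_1+\tau_2+\tau_3=0\), the origin minimises \(\sum_i\abs{x-r\tau_i}\). Hence \(\St(A_j)\ge3r\), and the mass is at least \(3m_0r\).
\end{proof}

\subsection{Initial data}
Let \(A\subset\Omega\) be a finite set containing the junctions. Assume that \(w\) is smooth on \(\Omega\setminus(\Gamma\cup A)\), constant near infinity if \(\Omega=\Rset^3\), and that \(\abs{Dw}\le C/\dist(\cdot,\Gamma\cup A)\). Assume also that near each point of \(\Gamma\setminus A\), one has \(w=\gamma_e(y/\abs y)\) in normal coordinates, where \(\gamma_e\) is a minimising geodesic with \(\Esing(\gamma_e)=\lambda(\gamma_e)^2/4\pi\). The last identity holds for systolic charges.

We multiply \(w\) by a cut-off function at distance \(\eps_n\) from \(\Gamma\cup A\). The resulting maps converge locally uniformly to \(w\) away from \(\Gamma\cup A\). Their energy is \((m_e+o(1))L_n\) per unit length along \(e\setminus A\), and at most \(CrL_n+C\) in a ball of radius \(r\) about a point of \(A\). They thus satisfy the assumptions of Theorem~\ref{thm_main}.

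\subsection{Concrete examples}
The systoles of the manifolds below are computed in \cite[\S9.3]{MRV}. We use the metrics given there, with any isometric embedding and any potential satisfying \eqref{eq_F}.

\subsubsection{Projective plane}
The Landau--de Gennes potential on symmetric traceless \(3\times3\) matrices satisfies \eqref{eq_F} in the nematic regime, with \(\N\simeq\Rset P^2\) \cite{Canevari}. There is a single nontrivial charge, and no triple junction. By Theorem~\ref{thm_main}, any well-prepared link of disclination lines moves by curvature up to the first singular time of this motion. An embedded planar loop shrinks smoothly to a point \cite{Grayson}, so that Corollary~\ref{cor_extinction} describes its evolution for all times.

\subsubsection{Orthorhombic space}
For biaxial nematics, \(\N=SU(2)/Q\), where \(Q\) is the quaternion group. The classes of \(\mathbf i\), \(\mathbf j\) and \(\mathbf k\) are systolic, and \(\mathbf i\,\mathbf j\,(-\mathbf k)=1\). The three types of disclination lines can therefore meet at a junction. For example, the complement of a planar theta-shaped network in \(\Rset^3\) has a free fundamental group generated by two meridians, which can be sent to \(\mathbf i\) and \(\mathbf j\). By Proposition~\ref{prop_systolic} and Theorem~\ref{thm_main}, these non-abelian networks move by curvature, with angles of \(120^\circ\).

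\subsubsection{Tetrahedral and icosahedral spaces}
In the binary tetrahedral group, the systolic elements are the quaternions with real part \(1/2\). The product of \(\frac12(1+\mathbf i+\mathbf j+\mathbf k)\) and \(\frac12(1+\mathbf i-\mathbf j-\mathbf k)\) has real part \(1/2\). In the binary icosahedral group, the systolic elements have real part \(\cos\frac\pi5\). If the unit axes of two of them have scalar product \(-1/\sqrt5\), then the real part of their product is
\[
\cos^2\tfrac\pi5+\tfrac1{\sqrt5}\sin^2\tfrac\pi5=\cos\tfrac\pi5 .
\]
Both spaces thus have systolic junctions, and Theorem~\ref{thm_main} applies. The binary icosahedral group is perfect, so the defects in the latter case are invisible in homology.

\end{document}
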